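# Dehn functions of Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a Kac–Moody group over a finite field with at least four elements whose Weyl group is irreducible, 2-spherical, and neither finite nor affine. We prove that the Dehn function of $G$ is exponential. The lower bound also holds for finitely presented symmetrizable Kac–Moody groups over rings, such as $E_{10}(\mathbb Z)$.

## 1. Introduction

Let $G$ be a finitely presented group. Its *Dehn function* $\operatorname{Dehn}_G(n)$ is the least $a$ such that every word of length at most $n$ representing $1$ is a product of at most $a$ conjugates of relators and their inverses. We write $f\preceq g$ if $f(n)\le cg(cn+c)+cn+c$ for some $c$, and $f\simeq g$ if $f\preceq g\preceq f$. Up to $\simeq$, the Dehn function does not depend on the presentation.

Let $A$ be a generalized Cartan matrix with Weyl group $(W,S)$. For a commutative ring $\Lambda$, let $\mathcal G_A(\Lambda)$ be the Kac–Moody group given by the presentation of Tits [T], and let $\mathrm{St}_A(\Lambda)$ be the Steinberg group in the sense of [Al]. We call $W$ *indefinite* if it is irreducible and neither finite nor affine. We call it *2-spherical* if all entries of its Coxeter matrix are finite.

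By a *twin building lattice* we mean a group of type-preserving isometries of a thick locally finite twin building that acts transitively, with finite stabilizers, on the pairs of opposite chambers. The main examples are the groups $\mathcal G_A(\mathbb F_q)$; we allow the action to have a finite kernel. Abramenko and Mühlherr [AM] proved that $\mathcal G_A(\mathbb F_q)$ is finitely presented if $W$ is 2-spherical and the following condition holds:

**(co)** In every residue of rank 2, the chambers opposite to a given chamber form a gallery connected set.

This condition holds if $q\ge4$, and for all $q$ if $A$ is simply laced [Ab]. Finite presentability can fail without it [Bi].

The problem we consider is to find the Dehn functions of these groups. The corresponding problem for arithmetic groups goes back to Thurston and Gromov. Irreducible nonuniform lattices in semisimple Lie groups have exponential Dehn function in rank 2 [LP] and quadratic Dehn function in higher rank [Y], [LY]. For $S$-arithmetic groups, which include the affine Kac–Moody groups over finite fields, see the conjectures and results in [BEW], [SW].

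In indefinite type, Caprace and Rémy [CR2] proved that the lattice is undistorted in the product of its two buildings, and higher finiteness properties are studied in [Ma]. As far as we know, no Dehn function had been determined in indefinite type, and no superquadratic lower bound was known. We prove the following.

**Theorem 1.** *Let $W$ be indefinite, and let $G$ be one of the following groups:*

*(a) a twin building lattice of type $(W,S)$;*

*(b) $\mathcal G_A(\Lambda)$ or $\mathrm{St}_A(\Lambda)$, where $A$ is symmetrizable and $\Lambda\neq0$.*

*If $G$ is finitely presented, then $\operatorname{Dehn}_G(n)\succeq 2^n$.*

**Theorem 2.** *Let $G$ be a twin building lattice of 2-spherical indefinite type satisfying (co), for example $\mathcal G_A(\mathbb F_q)$ of such a type with $q\ge 4$. Then $\operatorname{Dehn}_G(n)\simeq 2^n$.*

Thus a large rank does not bring the Dehn function down, as it does for Chevalley groups over $\mathbb Z$.

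| group | $E_8(\mathbb Z)$ | $E_r(\mathbb F_q)$, $r\ge10$ | $E_r(\mathbb Z)$, $r\ge10$ |
|---|---|---|---|
| Dehn function | $\simeq n^2$ by [LY] | $\simeq 2^n$ | $\succeq 2^n$ |

*Table 1: The series $E$. The groups in the last column are finitely presented by [Al].*

For large $q$, the derived group of $\mathcal G_A(\mathbb F_q)$ in Theorem 2 is simple modulo its finite centre and has property (T); see [CR1]. We therefore obtain simple Kazhdan groups whose Dehn function is exactly exponential. The first simple groups with at least exponential Dehn function were built by Zaremsky [Z] from self-similar groups. We give no upper bound over infinite rings or without (co), and we do not determine the Dehn function in affine type.

Our proof of the upper bound has a parallel in Shchigolev's study of cycles in subexpression graphs [Shch]. There a cycle is written as a sum of short cycles by repeatedly removing its maximal vertex. The two edges going down from that vertex fold a gallery along two walls, and the dihedral group generated by these walls determines what happens.

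We fill cycles in the graph of opposite pairs of chambers, and we count the short cycles used. Removing maximal vertices costs a constant factor per level, which gives the upper bound. For the lower bound, we unfold one gallery along two walls that generate an infinite dihedral group. In Kac–Moody groups the resulting cycle is a commutator of two root elements. To show that it has no small filling, we use the fact, also central in [Shch], that finite dihedral reflection subgroups have only finitely many orders.

Several other ingredients are borrowed. The filtration by codistance is due to Abramenko [Ab], and lower links are used as in [BeB]. Lemma 3.2.1 belongs to the theory of the imaginary cone [Fu]. Lemmas 3.2.2 and 3.3.1 are variants of the Grid Lemma and related results of Caprace and Marquis [CM]. The argument of Proposition 3.4.1 is modelled on Genevois's use of well-separated hyperplanes [Ge]. We prove all of these in the form we need.

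Section 3 contains the required geometry of indefinite Coxeter groups. Theorem 1 is proved in Section 4. It follows from Theorem 4.2.1, which gives the lower bound already for sums of cycles modulo 2. Theorem 2 is proved in Section 5.

## 2. Basics

### 2.1. Graphs and complexes

Sets of edges of a graph are added modulo 2. The *area* of an edge loop in a simplicial complex is the least number of conjugates of boundaries of triangles whose product is this loop. Simply connected complexes are understood to be nonempty and connected.

Let $X$ be a simplicial complex. Let $\mu$ be a function from its vertices to the nonnegative integers that takes different values at adjacent vertices. We write $X_k$ for the full subcomplex on the vertices with $\mu\le k$. The *lower link* of a vertex $v$ is the intersection of its link with $X_{\mu(v)-1}$.

**Lemma 2.1.1.** *Suppose that $X$ is connected, that its vertex degrees are bounded, and that the lower link of $v$ is simply connected whenever $\mu(v)>k_0$. Then $X_{k_0}$ is connected. Moreover, there is $c\ge1$ such that a loop of $X_{k_0}$ having area $a$ in $X_k$ has area at most $c^ka$ in $X_{k_0}$.*

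*Proof.* For $k>k_0$ we retract the 2-skeleton of $X_k$ into $X_{k-1}$. A simplex has at most one vertex $v$ with $\mu(v)=k$. Send $v$ to a vertex $v'$ of its lower link $L$, and send each edge $vu$ to a shortest path from $v'$ to $u$ in $L$. The boundary of a triangle containing $v$ then goes to a loop of bounded length in $L$.

There are finitely many possibilities for $L$ up to isomorphism, so this loop has area at most a constant $c$. Hence the retraction multiplies areas by at most $c$. Both claims follow by iteration. ∎

### 2.2. Coxeter groups

The set $S$ is finite, $\ell$ is the length function, and $m(s,t)$ is the Coxeter matrix. Let $V$ be the real vector space with basis $\{\alpha_s\}_{s\in S}$ and form $(\alpha_s|\alpha_t)=-\cos(\pi/m(s,t))$. The reflection in a root $\alpha$ is denoted by $\mathbf r_\alpha$. A vector is *nonnegative* if all its coordinates are, and its *height* is the sum of its coordinates.

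For $J\subset S$, let $V_J$ be the span of the $\alpha_s$ with $s\in J$. Let $J^\perp$ be the set of elements of $S\setminus J$ commuting with all of $J$. The set $J$ is *spherical* if $W_J$ is finite. We use the following standard facts; see [AB], [BB], [Dy].

**(C1)** If $f\in V^*$ and $f(\alpha_s)\ge0$ for all $s$, then the stabilizer of $f$ is generated by the $s$ with $f(\alpha_s)=0$.

**(C2)** Every subset of $W$ lies in a smallest parabolic subgroup, its *parabolic closure*. A strict inclusion of parabolic subgroups strictly increases the rank.

**(C3)** Let $W_J$ be irreducible and infinite. By the Perron–Frobenius theorem, there is $v_J=\sum_{s\in J}c_s\alpha_s$ with all $c_s>0$ and $(v_J|\alpha_s)\le0$ for $s\in J$. These inequalities are strict if $W_J$ is not affine. Clearly $(v_J|\alpha_t)=0$ for $t\in J^\perp$, and $(v_J|\alpha_t)<0$ for $t\notin J\cup J^\perp$.

**(C4)** The left and right descent sets of any element are spherical. An element $w$ is the shortest element of $W_IwW_J$ if and only if it has no left descent in $I$ and no right descent in $J$. In that case $W_I\cap wW_Jw^{-1}=W_K$, where $K=I\cap wJw^{-1}$.

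**(C5)** An infinite subgroup generated by two reflections equals $\langle\mathbf r_\alpha,\mathbf r_\beta\rangle$ for some positive roots with $(\alpha|\beta)\le-1$.

We also need one computation. Let $\alpha,\beta$ be linearly independent roots with $\xi=-(\alpha|\beta)\ge1$. Then the roots $\beta,\ \mathbf r_\beta\alpha,\ \mathbf r_\beta\mathbf r_\alpha\beta,\ldots$ are

$$p_{i+1}\beta+p_i\alpha\quad(i\ge0),\qquad p_0=0,\quad p_1=1,\quad p_{i+1}=2\xi p_i-p_{i-1},\tag{2.2.1}$$

and the sequence $p_i$ is strictly increasing.

### 2.3. Walls, chambers and residues

We identify the chambers of the Coxeter complex with the elements of $W$. A root $\alpha$ defines the half-space $\Sigma_\alpha=\{w\mid w^{-1}\alpha>0\}$. The *wall* $H_\alpha=H_{-\alpha}$ separates $\Sigma_\alpha$ from $\Sigma_{-\alpha}$. A gallery is minimal if and only if it passes through no wall twice.

One of $\Sigma_\alpha,\Sigma_\beta$ contains the other if and only if $(\alpha|\beta)\ge1$ [BrH]. Two distinct walls $H_\alpha,H_\beta$ *cross* if the following equivalent conditions hold:

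- $|(\alpha|\beta)|<1$;
- all four sets $\Sigma_{\pm\alpha}\cap\Sigma_{\pm\beta}$ are nonempty;
- $\langle\mathbf r_\alpha,\mathbf r_\beta\rangle$ is finite.

Otherwise they are *parallel*.

Let $\operatorname{Sep}(x,y)$ be the set of walls separating the chambers $x$ and $y$. We represent each of them by the root $\alpha$ with $x\in\Sigma_\alpha$, and we put $H_\alpha\le H_\beta$ if $\Sigma_\alpha\subset\Sigma_\beta$. Two distinct walls of $\operatorname{Sep}(x,y)$ are comparable exactly when they are parallel, and then $(\alpha|\beta)\ge1$.

A *residue* is a coset $uW_I$. It is *proper* if $I\ne S$. A wall *cuts* it if the residue has chambers on both sides of the wall, or equivalently if the reflection in the wall lies in $uW_Iu^{-1}$. If $H\le H'\le H''$, then a residue cut by $H$ and $H''$ is also cut by $H'$. No wall separating a chamber from the nearest chamber of a residue cuts that residue.

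The next lemma is known; see [BrH], [NR].

**Lemma 2.3.1.**

*(i) The set $E$ of values $(\alpha|\beta)\in(-1,1)$, where $\alpha,\beta$ are roots, is finite.*

*(ii) There is $N_0$ such that every family of pairwise crossing walls has at most $N_0$ members. Hence any $n$ walls of $\operatorname{Sep}(x,y)$ include a chain of at least $n/N_0$ walls.*

*(iii) There are finitely many positive roots of height below any given bound.*

*Proof.* (i) A finite order of a product of two reflections divides a finite entry of the Coxeter matrix [Shch, §2.6]. So every element of $E$ has the form $\cos(\pi j/m(s,t))$.

(ii) Suppose that $n$ roots have all their pairwise products equal to the same $e\in E$. Their Gram matrix has rank at least $n-1$, so $n\le|S|+1$. The first claim now follows from Ramsey's theorem, and the second from Dilworth's theorem.

(iii) By (i), the positive values of the form on pairs of roots are bounded below by some $\eta>0$. For a nonsimple positive root $\beta$ there is $s$ with $(\beta|\alpha_s)>0$. The root $s\beta$ is then positive, and its height is smaller by at least $2\eta$. So a positive root of bounded height is obtained from a simple root by boundedly many simple reflections. ∎

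### 2.4. Twin buildings

We follow [AB]. A twin building consists of two buildings $\Delta_+,\Delta_-$ of type $(W,S)$, with Weyl distance $\delta$, and a *codistance* $\delta^*:\Delta_+\times\Delta_-\to W$. Chambers $x,y$ are *opposite* if $\delta^*(x,y)=1$. The following rule is used throughout.

**(P)** Let $\delta^*(x,y)=w$. As $x$ runs over its $s$-panel, the codistance takes exactly the values $w$ and $sw$, and it takes the longer one exactly once. The same holds for $y$, with the values $w$ and $ws$.

For an integer $D\ge1$, let $\mathcal O_D$ be the graph whose vertices are the opposite pairs $(x,y)$. Two distinct pairs are adjacent if their gallery distance is at most $D$ in each coordinate.

## 3. Subexpressions and remote walls

In Sections 3 and 4 the group $W$ is indefinite.

### 3.1. Block length

The *block length* $\|w\|$ is the least $k$ such that $w$ is a product of $k$ elements of proper standard parabolic subgroups. It is subadditive, and $\|w^{-1}\|=\|w\|\le\ell(w)$. We put $d(x,y)=\|x^{-1}y\|$ in the Coxeter complex and $d(x,y)=\|\delta(x,y)\|$ in a building. Replacing $x$ or $y$ by an adjacent chamber changes $d(x,y)$ by at most $1$.

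The *target* of a subexpression is the product of the letters it retains.

**Lemma 3.1.1.** *If $u$ is the target of a subexpression of a reduced expression for $w$, then $\|u\|\le\|w\|$. In particular, $d(p,p')\le d(x,y)$ whenever $p,p'$ lie on a minimal gallery from $x$ to $y$.*

*Proof.* Write $w$ as a word consisting of $\|w\|$ blocks, each of which omits some letter. This word contains a reduced expression for $w$. By the subword property of the Bruhat order, that expression contains one for $u$. ∎

**Lemma 3.1.2.** *If $x\in\Delta_+$ and $y\in\Delta_-$ are opposite, then for all $x'\in\Delta_+$ and $y'\in\Delta_-$,*
$$\|\delta^*(x',y')\|\le d(x',x)+d(y,y').$$

*Proof.* Move $x$ to $x'$ and $y$ to $y'$ along minimal galleries. By (P), we have $\delta^*(x',y')=uu'$, where $u$ and $u'$ are targets of subexpressions of reduced expressions for $\delta(x',x)$ and $\delta(y,y')$. Apply Lemma 3.1.1. ∎

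### 3.2. Infinite dihedral subgroups

Part (i) of the following lemma is the only place where we need $W$ not to be affine.

**Lemma 3.2.1.** *Let $\gamma\ne\gamma'$ be roots with $(\gamma|\gamma')\ge1$, and let $z=\gamma-\gamma'$.*

*(i) The stabilizer of the functional $(z|\cdot)$ is a proper parabolic subgroup.*

*(ii) Either $z$ or $-z$ is nonnegative.*

*(iii) If $z\in V_I$, then $\mathbf r_\gamma,\mathbf r_{\gamma'}\in W_I$.*

*Proof.* Exchanging the roots if necessary, we may assume that $\Sigma_{\gamma'}\subsetneq\Sigma_\gamma$. Put $\alpha=\gamma$ and $\beta=-\gamma'$. Then $z=\alpha+\beta$, $(\alpha|\beta)\le-1$, and $\Sigma_\alpha\cap\Sigma_\beta\ne\varnothing$. By Lemma 2.3.1(iii), we can choose $u\in\Sigma_\alpha\cap\Sigma_\beta$ so that the nonnegative vector $z_0=u^{-1}z$ has minimal height.

We claim that $(z_0|\alpha_s)\le0$ for all $s$. Suppose that $(z_0|\alpha_s)>0$. Since $(z|\alpha)=(z|\beta)\le0$, the root $\alpha_s$ is neither $u^{-1}\alpha$ nor $u^{-1}\beta$. Hence $us\in\Sigma_\alpha\cap\Sigma_\beta$. But $sz_0$ has smaller height than $z_0$, a contradiction.

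(i) By the claim and (C1), the stabilizer of $(z_0|\cdot)$ is a standard parabolic subgroup. It is proper because $(z_0|v_S)<0$ by (C3). Now conjugate by $u$.

(ii) If $\ell(sw)>\ell(w)$, then $swz_0-wz_0=-2(z_0|w^{-1}\alpha_s)\alpha_s$ is nonnegative. By induction, every $wz_0$ is nonnegative, and in particular so is $z$.

(iii) Let $f\in V^*$ take the value $0$ on $\alpha_s$ for $s\in I$ and the value $1$ on the other simple roots. Then $f(\alpha)=-f(\beta)$. By (C1), it suffices to show that these values are zero.

If they are not, we may assume by symmetry that $f(\beta)<0$. Then $f$ is negative on all the roots (2.2.1), so these infinitely many roots are negative. However, $u^{-1}$ makes all of them positive. This is impossible. ∎

For parallel walls $H,H'$, let $P(H,H')$ be the parabolic closure of their two reflections. It is infinite. It is also irreducible, since the two reflections do not commute and therefore lie in the same irreducible factor.

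We call $H$ and $H'$ *remote* if they are parallel and $P(H,H')=W$. Thus no proper residue is cut by two remote walls.

For every proper infinite irreducible parabolic subgroup $P$, fix $u$ and $J$ with $P=uW_Ju^{-1}$ and put $R_P=uW_{J\cup J^\perp}$. This residue is proper because $W$ is irreducible. It is cut by every wall whose reflection lies in $P$.

**Lemma 3.2.2.** *Put $N=N_0|E|^2+1$. Let $H,H'$ be parallel walls, let $P=P(H,H')$, and let $x,y$ be chambers.*

*(i) If $P=W$, then at most $N$ walls of $\operatorname{Sep}(x,y)$ cross both $H$ and $H'$.*

*(ii) If $P\neq W$, then at most $N$ walls of $\operatorname{Sep}(x,y)$ cross both $H$ and $H'$ without cutting $R_P$.*

*Proof.* Suppose that there are more than $N$ such walls. More than $N_0$ of their roots have the same pair of products with fixed roots of $H$ and $H'$. Two of these roots, say $\gamma$ and $\gamma'$, define parallel walls, so $(\gamma|\gamma')\ge1$.

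The vector $z=\gamma-\gamma'$ is orthogonal to the roots of $H$ and $H'$. By Lemma 3.2.1(i), the group $P$ fixes $(z|\cdot)$ and is proper. This proves (i).

For (ii), translate so that $P=W_J$ and $R_P=W_{J\cup J^\perp}$. Then $(z|\alpha_s)=0$ for $s\in J$, so $(z|v_J)=0$. By Lemma 3.2.1(ii) and (C3), we get $z\in V_{J\cup J^\perp}$. By Lemma 3.2.1(iii), the wall $H_\gamma$ cuts $R_P$, a contradiction. ∎

### 3.3. Finding remote walls

**Lemma 3.3.1.** *There is $g\in W$ such that $\|g^k\|\ge k$ for all $k\ge0$.*

*Proof.* There are infinitely many walls, so some two are parallel by Lemma 2.3.1(ii). Choose a parallel pair whose parabolic closure has maximal rank, and translate it so that this closure is $W_J$. Let $\mathcal D=\langle\mathbf r_\alpha,\mathbf r_\beta\rangle$ be the group generated by the pair, with $\alpha,\beta$ as in (C5). The supports of $\alpha$ and $\beta$ have union $J$.

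Suppose that $J\ne S$. Choose $t\notin J\cup J^\perp$, and name the roots so that $(\beta|\alpha_t)<0$. Then $\beta'=t\beta=\beta+\lambda\alpha_t$ with $\lambda>0$. Hence $\mathbf r_{\beta'}\notin W_J$ and $(\alpha|\beta')\le-1$.

The chamber $1$ lies in $\Sigma_\alpha$ and in neither $\Sigma_{-\beta'}$ nor $\Sigma_{-\beta}$. So both of these half-spaces are contained in $\Sigma_\alpha$. Applying $\mathbf r_\alpha$ to the second inclusion and taking complements, we obtain
$$\Sigma_{-\beta'}\subset\Sigma_\alpha\subset\Sigma_{\mathbf r_\alpha\beta}.$$
Therefore $P(H_{\beta'},H_{\mathbf r_\alpha\beta})$ contains $\mathbf r_\alpha$. It then contains $\mathcal D$, and hence $W_J$. It also contains $\mathbf r_{\beta'}$, contrary to maximality. Thus $J=S$.

The roots of any two distinct reflections of $\mathcal D$ span the same plane. Parabolic subgroups are stabilizers of functionals by (C1), so any two walls of $\mathcal D$ are remote. Put $g=\mathbf r_\beta\mathbf r_\alpha$. The walls of the first $2k$ roots (2.2.1) separate $1$ from $g^k$. A proper residue is cut by at most one of them, so $\|g^k\|\ge2k$. ∎

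**Lemma 3.3.2.** *Let $n=3^{|S|}$. Suppose that a minimal gallery passes through walls $H_0<\dots<H_n$, and let $p_i$ be its chamber just before $H_i$. If $d(p_i,p_{i+1})\ge4N+2$ for all $i<n$, then $H_0$ and $H_n$ are remote.*

*Proof.* Suppose that $P(H_0,H_n)\ne W$. The group $P(H_i,H_j)$ can only decrease when the interval $[i,j]$ shrinks. Starting from $[0,n]$, replace the interval by its first or last third whenever this makes the group strictly smaller. By (C2), this happens fewer than $|S|$ times. We obtain indices $a<b<c<e$ with
$$P:=P(H_a,H_b)=P(H_c,H_e)\neq W.$$

Let $p$ be $p_b$ or $p_c$, let $p'$ be the chamber of $R_P$ nearest to $p$, and let $M\in\operatorname{Sep}(p,p')$. The wall $M$ does not cut $R_P$, so it differs from $H_a,H_b,H_c,H_e$. The gallery passes through $M$ at most once. Hence $M$ separates $R_P$ either from both $p_a$ and $p_b$, or from both $p_c$ and $p_e$.

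If $M$ separates $R_P$ from $p_i$, where $i\in\{a,b,c,e\}$, then $M$ crosses $H_i$. Indeed, $p_i$ and its neighbour across $H_i$ lie in two of the four intersections of half-spaces, and $R_P$ meets the other two.

Lemma 3.2.2(ii) now gives $|\operatorname{Sep}(p,p')|\le2N$. Since $R_P$ is proper, $d(p_b,p_c)\le4N+1$. On the other hand, $d(p_b,p_c)\ge d(p_b,p_{b+1})\ge4N+2$ by Lemma 3.1.1, a contradiction. ∎

**Corollary 3.3.3.** *There is $C>0$ with the following property. For all $s\in S$ and all chambers $x,y$, the set $\operatorname{Sep}(x,y)$ contains at least $d(x,y)/C-1$ pairwise remote walls whose reflections are conjugate to $s$.*

*Proof.* Divide a minimal gallery from $x$ to $y$ into consecutive pieces of block length $4N+2$ and a remainder of smaller block length. There are at least $d(x,y)/(4N+2)-1$ pieces, and each contains a step of type $s$. Select one such step in the first, third, fifth, … piece.

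At least a fraction $1/N_0$ of the selected walls form a chain. By Lemma 3.1.1, this chain satisfies the spacing condition of Lemma 3.3.2. Keep every $3^{|S|}$-th wall of the chain, beginning with the first. Consecutive kept walls are remote, and hence all kept walls are pairwise remote. We can take $C=2N_0\,3^{|S|}(4N+2)$. ∎

### 3.4. Detours

Put $\varepsilon=1/(CN)$.

**Proposition 3.4.1.** *In a building of type $(W,S)$, let $p$ lie on a minimal gallery between distinct chambers $x$ and $y$. Suppose that a gallery of length $l$ joins $x$ to $y$ and that $d(p,z)\ge k$ for all its chambers $z$. Then $l\ge2^{\varepsilon k-3}$.*

*Proof.* An apartment containing $x$ and $y$ contains $p$. The retraction onto it centred at $p$ preserves $\delta(p,\cdot)$. So we may work in the Coxeter complex, allowing the gallery to repeat chambers.

Let $\langle z,z'\rangle$ be the largest number of pairwise remote walls in $\operatorname{Sep}(p,z)\cap\operatorname{Sep}(p,z')$. We claim that
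$$\langle z,z''\rangle\ge\min\{\langle z,z'\rangle,\langle z',z''\rangle\}-N.\tag{3.4.1}$$

Let $n$ be the minimum. We may assume that $n>N$. In $\operatorname{Sep}(p,z')$, take pairwise remote walls $H_1<\dots<H_n$ separating $p$ from $z$, and pairwise remote walls $M_1<\dots<M_n$ separating $p$ from $z''$.

By Lemma 3.2.2(i), there are $i\ge n-N$ and $j\ge n-1$ such that $H_i$ does not cross $M_j$. If $H_i\le M_j$, then $H_1,\dots,H_i$ separate $p$ from $z''$. If $M_j\le H_i$, then $M_1,\dots,M_j$ separate $p$ from $z$. This proves (3.4.1).

By Corollary 3.3.3, consecutive chambers of the gallery satisfy $\langle z,z'\rangle\ge k/C-2$. Halving the gallery repeatedly and using (3.4.1), we get
$$\langle x,y\rangle\ge k/C-2-N\lceil\log_2l\rceil.$$
No wall separates $p$ from both $x$ and $y$, so the left side is $0$. The bound follows. ∎

## 4. Cycles with two folds

### 4.1. A shortest gallery between two walls

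**Lemma 4.1.1.** *There is $C_1$ such that for all $s\in S$ and all integers $k\ge3$ there is a reduced expression $(s_1,\dots,s_m)$ with the following properties.*

*(i) We have $m\le C_1k$ and $\|s_1\cdots s_m\|\ge k$.*

*(ii) The first and last walls of its gallery are parallel, and $s_1$ is conjugate to $s$.*

*(iii) The expressions $(s_{m-1},\dots,s_2,s_1,s_2,\dots,s_{m-1})$ and $(s_2,\dots,s_{m-1},s_m,s_{m-1},\dots,s_2)$ are reduced.*

*Proof.* Let $g$ be as in Lemma 3.3.1 and put $j=\lceil C(k+1)\rceil$. By Corollary 3.3.3, the set $\operatorname{Sep}(1,g^j)$ contains pairwise remote walls $H_1<\dots<H_k$ whose reflections are conjugate to $s$.

Among the galleries whose first step passes through $H_1$ and whose last step passes through $H_k$, choose a shortest one, $v_0,\dots,v_m$. Let $(s_1,\dots,s_m)$ be its type. Then $m\le j\ell(g)$, and (ii) holds.

The part $v_1,\dots,v_{m-1}$ is minimal and passes through neither $H_1$ nor $H_k$, since otherwise the gallery could be shortened. So the whole gallery is minimal, and it passes through all of $H_1,\dots,H_k$. A proper residue is cut by at most one of these walls. This gives (i).

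Let $\mathbf r$ be the reflection in $H_1$. Any gallery from $\mathbf rv_{m-1}$ to $v_{m-1}$ has a step through $H_1$. Consider its part after that step and the mirror image of its part before that step. Each joins $v_{m-1}$ to a chamber with a panel on $H_1$, so each has length at least $m-2$. The total length is therefore at least $2m-3$.

Thus the gallery $\mathbf rv_{m-1},\dots,\mathbf rv_1,v_1,\dots,v_{m-1}$ is minimal. Its type is the first expression in (iii). The second expression is treated in the same way. ∎

### 4.2. The cycles

Consider a thick twin building of type $(W,S)$, not necessarily locally finite. Take an expression as in Lemma 4.1.1, and put $v_l=s_1\cdots s_l$ and $w=v_m$. Choose $x_0\in\Delta_+$ and $y_m\in\Delta_-$ with $\delta^*(x_0,y_m)=w$. For $i,j\in\{0,1\}$, choose galleries without repetitions

$$x_0,x^i_1,\dots,x^i_{m-1}\ \text{ of type }(s_1,\dots,s_{m-1}),\qquad y_m,y^j_{m-1},\dots,y^j_1\ \text{ of type }(s_m,\dots,s_2),$$

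such that $x^0_1\ne x^1_1$ and $y^0_{m-1}\ne y^1_{m-1}$. This is possible by thickness. By Lemma 4.1.1(iii), the galleries

$$x^0_{m-1},\dots,x^0_1,x^1_1,\dots,x^1_{m-1}\qquad\text{and}\qquad y^0_1,\dots,y^0_{m-1},y^1_{m-1},\dots,y^1_1\tag{4.2.1}$$

are minimal.

By (P), we have $\delta^*(x_0,y^j_l)=v_l$, and then $\delta^*(x^i_h,y^j_l)=s_{h+1}\cdots s_l$ for $h\le l$. So we get four disjoint paths in $\mathcal O_1$:
$$\pi^{ij}=\bigl((x^i_l,y^j_l)\bigr)_{1\le l\le m-1}.$$
The initial vertices of $\pi^{0j}$ and $\pi^{1j}$ are adjacent. So are the final vertices of $\pi^{i0}$ and $\pi^{i1}$. The four paths and these four edges form a cycle $Z_k$ of length $4(m-1)\le4C_1k$.

**Theorem 4.2.1.** *If $Z_k$ is a sum of $n$ triangles of $\mathcal O_D$, then $Dn\ge2^{\varepsilon(k/2-D-1)-3}$.*

*Proof.* Colour a vertex $(x,y)$ red if $d(x_0,x)\ge\|w\|/2$, and blue otherwise. By Lemma 3.1.2, every blue vertex satisfies $d(y_m,y)>\|w\|/2$. Call an edge *mixed* if its ends have different colours.

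Along $\pi^{ij}$, the number $d(x_0,x^i_l)=\|v_l\|$ does not decrease. It starts at $1$ and ends at a value at least $\|w\|-1$. Since $\|w\|\ge3$, the cycle $Z_k$ has exactly four mixed edges, one edge $e^{ij}$ on each path $\pi^{ij}$.

Every triangle has zero or two mixed edges. Form a multigraph whose vertices are the mixed edges, and let each of our triangles with two mixed edges join them. Its vertices of odd degree are exactly the $e^{ij}$. So a path of length at most $n$ joins $e^{00}$ to some $e^{ij}$ with $(i,j)\ne(0,0)$.

Suppose that $i=1$. Take the first coordinates of the red ends of the mixed edges along this path, and join consecutive ones by minimal galleries. For some $l$, we get a gallery of length at most $Dn$ from $x^0_l$ to $x^1_l$. Its chambers $z$ satisfy $d(x_0,z)\ge k/2-D$, and hence $d(x^0_1,z)\ge k/2-D-1$. By (4.2.1), Proposition 3.4.1 applies with $p=x^0_1$ and gives the bound.

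If $j=1$, use the second coordinates of the blue ends and $p=y^0_{m-1}$. ∎

### 4.3. Lifting the cycles

Let a group $G$ act on the twin building by type-preserving isometries, and let $o=(c_+,c_-)$ be an opposite pair. We say that the cycles $Z_k$ *lift* if there is a finite set $F\subset G$ with the following property. For every $k\ge3$, there is a closed sequence of elements $h_t\in G$ such that $h_to$ runs once through $Z_k$ and $h_t^{-1}h_{t+1}\in F^{\pm1}$.

**Lemma 4.3.1.** *If $G$ is finitely presented and the cycles $Z_k$ lift, then $\operatorname{Dehn}_G(n)\succeq2^n$.*

*Proof.* Take a finite presentation whose generators include $F$. Let $b$ bound the lengths of its relators. Choose $D$ so that every word of length at most $b+1$ moves $o$ by at most $D$ in each coordinate.

The lift of $Z_k$ gives a word of length at most $4C_1k$ representing $1$. This word is a product of at most $\operatorname{Dehn}_G(4C_1k)$ conjugates of relators and their inverses. Map the corresponding loops to $\mathcal O_D$ by $h\mapsto ho$ and count edges modulo 2. The conjugating paths cancel, and each relator loop becomes a sum of at most $b$ triangles. Theorem 4.2.1 gives
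$$Db\operatorname{Dehn}_G(4C_1k)\ge2^{\varepsilon(k/2-D-1)-3}.\qquad∎$$

*Proof of Theorem 1.* (a) The group $G$ is transitive on the vertices of $\mathcal O_1$. Let $F$ be the set of elements taking $o$ to a neighbour of $o$. It is finite, since the graph is locally finite and the stabilizers are finite. So the cycles lift.

(b) We write $a_s$ for the simple roots of the Kac–Moody algebra, and $(\ ,\ )$ for an invariant form in which real roots have positive norm. The group $G$ contains root elements $e_a(\lambda)$, for real roots $a$ and $\lambda\in\Lambda$, and lifts $n_s$ of the simple reflections. We need two of the defining relations [T], [Al]:

- $n_se_a(\lambda)n_s^{-1}=e_{sa}(\pm\lambda)$;
- $e_a(\lambda)$ and $e_b(\lambda')$ commute if $\{a,b\}$ is prenilpotent and no $ia+jb$ with integers $i,j\ge1$ is a real root.

Let $\mathbb K$ be the quotient of $\Lambda$ by a maximal ideal. Then $G$ acts on the thick twin building of $\mathcal G_A(\mathbb K)$. Let $o=(c_+,c_-)$ be its standard pair. The element $e_a(\pm1)$ fixes $vc_+$ exactly when $v^{-1}a>0$, and it fixes $vc_-$ exactly when $v^{-1}a<0$.

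Apply Lemma 4.1.1 to an $s$ for which $a_s$ has maximal norm. Put $a=a_{s_1}$ and $b=v_{m-1}a_{s_m}$. Both roots are positive and are made negative by $w^{-1}$, so the pair is prenilpotent.

Their reflections generate an infinite group. Hence $(a,b)>0$: otherwise, as in (2.2.1), infinitely many real roots would be nonnegative combinations of $a$ and $b$, and $w^{-1}$ would make them all negative. Therefore $ia+jb$ has larger norm than $a$ for $i,j\ge1$. Since $a$ has maximal norm among real roots, $ia+jb$ is not a real root.

Put $\tilde v_l=n_{s_1}\cdots n_{s_l}$. We have shown that the elements
$$u=e_a(1),\qquad u'=\tilde v_{m-1}\,e_{a_{s_m}}(1)\,\tilde v_{m-1}^{-1}=e_b(\pm1)$$
commute. The element $u$ fixes $c_+$ and $u'$ fixes $wc_-$. For $1\le l\le m-1$, the element $u$ fixes $v_lc_-$ and moves $v_lc_+$, whereas $u'$ fixes $v_lc_+$ and moves $v_lc_-$. So in Section 4.2 we may take
$$x_0=c_+,\qquad y_m=wc_-,\qquad x^i_l=u^iv_lc_+,\qquad y^j_l=u'^{\,j}v_lc_-.$$

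Then $u^iu'^{\,j}\tilde v_l\,o=(x^i_l,y^j_l)$. Along $Z_k$, consecutive elements $u^iu'^{\,j}\tilde v_l$ differ by right multiplication by one of $n_t$, $e_{a_t}(1)$, $n_t^{-1}e_{a_t}(1)n_t$ with $t\in S$, or by an inverse of one of these. So the cycles lift.

In both cases the result follows from Lemma 4.3.1. ∎

## 5. Proof of Theorem 2

In this section $G$ is a twin building lattice of 2-spherical type satisfying (co). We regard $\Delta_+\times\Delta_-$ as a building of type $W\times W$. Its residues are the products $\rho=R\times T$ of residues of types $I,J\subset S$. Such a residue has *type* $(I,J)$ and *rank* $|I|+|J|$.

The *level* of a chamber $(x,y)$ is $\ell(\delta^*(x,y))$. By (P), the codistances on $\rho$ form one double coset $W_Iw_\rho W_J$, where $w_\rho$ denotes its shortest element. Let $Y(\rho)$ be the set of chambers of $\rho$ with codistance $w_\rho$. By (C4) and (P), every chamber of $\rho$ is joined to $Y(\rho)$ by a gallery in $\rho$ along which the level decreases.

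### 5.1. The lowest chambers of a residue

**Lemma 5.1.1.** *The set $Y(\rho)$ is gallery connected.*

*Proof.* This is clear in rank at most 1. Suppose that $\rho=R\times\{y\}$ has rank 2. Then $Y(\rho)$ consists of the chambers opposite in $R$ to the projection of $y$ on $R$ [AB, §5.8], so (co) applies. The case $\rho=\{x\}\times T$ is symmetric.

Suppose that $R$ and $T$ are both panels. A row $\{x\}\times T$ that meets $Y(\rho)$ has exactly one chamber outside $Y(\rho)$. Since $|T|\ge3$, any two such rows meet $Y(\rho)$ in a common column. So $Y(\rho)$ is connected.

In general, take a gallery in $\rho$ with ends in $Y(\rho)$, and suppose that its maximal level $h$ exceeds $\ell(w_\rho)$. Let $z_1,\dots,z_t$ be a maximal run of consecutive chambers of level $h$, with neighbours $z_0$ and $z_{t+1}$. The chambers of the run have the same codistance. By (C4), this codistance has a left descent in $I$ or a right descent in $J$. Fix one, and choose $z_i'\neq z_i$ in the panel of $z_i$ of that type.

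All terms of the sequence $z_0,z_1',\dots,z_t',z_{t+1}$ have level below $h$. Any two consecutive terms lie in a residue $\sigma\subset\rho$ of rank at most 2. They can therefore be joined through $Y(\sigma)$ while staying below level $h$. Doing this for every run lowers the maximal level, and induction finishes the proof. ∎

For a spherical residue $\rho$, let $Y_\rho$ be the subcomplex of the simplicial building $\rho$ formed by the chambers in $Y(\rho)$ and their faces. Its vertices have types in $I\sqcup J$. Its nonempty simplices correspond to the residues $\sigma\subsetneq\rho$ meeting $Y(\rho)$, and the link of $\sigma$ is $Y_\sigma$.

Put $w=w_\rho$ and $K=I\cap wJw^{-1}$. An element of $K$ corresponds to an equality $sw=wt$ with $s\in I$ and $t\in J$. This is the condition for a double fold in [Shch, §3.1]. The next two proofs treat the cases $K\ne I$ and $K=I$ differently.

**Lemma 5.1.2.** *If $\rho$ is spherical, $|J|\ge2$ and $K\ne I$, then $Y_\rho$ is simply connected.*

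*Proof.* A gallery connected complex remains connected when restricted to any set of at least two types. Delete from $Y_\rho$ the vertices with types in $I$, one type at a time. Vertices of the same type are not adjacent. At each stage their links are connected, by Lemma 5.1.1 and the assumption $|J|\ge2$. Hence every loop of the connected complex $Y_\rho$ can be moved into the subcomplex $Y'$ spanned by the types in $J$.

Fix $(x,y_0)\in Y(\rho)$ and $r\in I\setminus K$. Let $v$ be the vertex of $x$ of type $r$.

A maximal simplex of $Y'$ is a chamber $y\in T$ such that $(x',y)\in Y(\rho)$ for some $x'$. Comparing $(x,y)$ with $(x,y_0)$ and with $(x',y)$, and using (C4), we get
$$\delta^*(x,y)\in wW_J\cap W_Iw=W_Kw.$$
So the $K$-residue of $x$ contains a chamber $x''$ with $\delta^*(x'',y)=w$. Since $r\notin K$, the vertex $v$ belongs to $x''$. Thus $Y'$ lies in the star of $v$, and every loop contracts. ∎

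### 5.2. Removing a maximal vertex

Let $X$ be the order complex of the poset of spherical residues of $\Delta_+\times\Delta_-$. Its vertex degrees are bounded, since the buildings are locally finite and $G$ is transitive on the chambers of each. Put
$$\mu(\rho)=(2|S|+1)\,\ell(w_\rho)+\operatorname{rank}\rho.$$
Adjacent vertices have different values of $\mu$. The vertices of $X_{2|S|}$ are the residues containing an opposite pair.

**Lemma 5.2.1.** *If $w=w_\rho\ne1$, then the lower link of $\rho$ is simply connected.*

*Proof.* Let $\rho$ have type $(I,J)$. Let $L$ and $L'$ be the left and right descent sets of $w$. Both are nonempty and spherical.

A residue strictly contained in $\rho$ has smaller $\mu$ exactly when it meets $Y(\rho)$. By (C4), a residue of type $(I',J')$ strictly containing $\rho$ has smaller $\mu$ exactly when $I'$ meets $L$ or $J'$ meets $L'$. Let $U$ be the poset of spherical types of this second kind. The lower link is the join of the order complex of $U$ with the barycentric subdivision of $Y_\rho$.

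*Case 1: $I=\varnothing$ or $J=\varnothing$.* By symmetry, let $I=\varnothing$. Put $J''=J\cup(J'\cap L')$. The inequalities
$$(I',J')\ \ge\ (I'\cap L,J'')\ \le\ (L,J'')\ \ge\ (L,J)$$
connect the identity of $U$ to a constant map through order-preserving maps. So $U$ is contractible, and so is the join.

In the remaining cases $Y_\rho$ has positive dimension, and it is connected by Lemma 5.1.1. Its join with any nonempty complex is simply connected. So it suffices to show that $U\ne\varnothing$ or that $Y_\rho$ is simply connected.

*Case 2: $I\neq\varnothing$ and $|J|=1$.* For $t\in L'$, we have $(I,J\cup\{t\})\in U$, because $W$ is 2-spherical.

*Case 3: $I\ne\varnothing$, $|J|\ge2$ and $K=I$.* Let $w_I$ be the longest element of $W_I$. Then $w_Iw=ww'$ for some $w'\in W_J$, and lengths add in both products. So $I\cup L$ consists of left descents of this element and is spherical. Hence $(I\cup L,J)\in U$.

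*Case 4: $|J|\ge2$ and $K\ne I$.* Apply Lemma 5.1.2. ∎

### 5.3. Counting triangles

*Proof of Theorem 2.* The complex $X$ is the Davis realization of $\Delta_+\times\Delta_-$. It carries a piecewise Euclidean CAT(0) metric with finitely many shapes of cells [Da].

Consider an edge loop of length $n\ge1$ in $X_{2|S|}$. The standard filling by geodesics from one of its vertices [BH, III.Γ.1] uses $O(n^2)$ triangles, all within distance $O(n)$ of the loop. Spherical residues have bounded diameter, so $\mu$ changes by a bounded amount along an edge. Thus the loop has area $O(n^2)$ in $X_k$ for some $k=O(n)$.

By Lemmas 5.2.1 and 2.1.1, the complex $X_{2|S|}$ is connected, and the loop has area at most $2^{O(n)}$ in it. In particular, $X_{2|S|}$ is simply connected.

Each vertex of $X_{2|S|}$ is a finite residue containing an opposite pair. Hence $G$ acts on this locally finite complex cocompactly and with finite stabilizers. It follows that $G$ is finitely presented and $\operatorname{Dehn}_G(n)\preceq2^n$. Theorem 1 gives the opposite inequality. ∎
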